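\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}

\begin{document}

\title[Periodic orbits of the restricted three-body problem]{A waist at infinity and the multiplicity of periodic orbits in the restricted three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the planar circular restricted three-body problem with an arbitrary mass ratio and with regularized collisions. Energy levels with infinitely many periodic orbits are known in perturbative regimes and in a few special ranges of the parameters. We prove that, for every mass ratio, almost every negative energy level carries infinitely many periodic orbits. These orbits travel arbitrarily far from the primaries, and they accumulate on an orbit that is parabolic in both time directions.
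\end{abstract}

\maketitle

\section{Introduction}

Waist theorems turn one locally minimizing periodic orbit, a waist, into infinitely many periodic orbits. The prototype is due to Bangert \cite{Ban80}, who also showed that a shrinking end of a complete surface can play the role of the minimizer. The scheme was carried over to magnetic Tonelli systems on closed surfaces in a series of works including \cite{AMMP17, AM19}, which Abbondandolo, Asselle, Benedetti, Mazzucchelli and Taimanov concluded with the case of the 2-sphere \cite{AABMT17}. One sets up a mountain pass from each iterate of the waist, recovers the missing compactness on almost every energy level by a monotonicity argument, and shows that finitely many orbits cannot account for all the minimax values. Here we apply this idea to a problem of celestial mechanics, in which the waist sits at infinity.

Let us describe the system. Two primaries of masses $m_1=1-\mu$ and $m_2=\mu$, where $\mu\in(0,1)$, move on circles around their center of mass. In the rotating frame they rest at the points $a_1=-\mu$ and $a_2=1-\mu$ of the plane $\C$. A massless body attracted by them is governed by the Lagrangian
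\[
L(q,\dot q)=\tfrac12|\dot q+iq|^2+U(q),\qquad U(q)=\frac{m_1}{|q-a_1|}+\frac{m_2}{|q-a_2|}.
\]
This is the planar circular restricted three-body problem. It is a magnetic system, with the Coriolis force in the role of the Lorentz force. As is customary, orbits are continued through collisions by regularization, see Section~\ref{ss:principle}.

The motion preserves the energy
\[
E(q,\dot q)=\tfrac12|\dot q|^2-\tfrac12|q|^2-U(q),
\]
which is $-1/2$ times the Jacobi constant. We will be concerned with negative energies. The energies of the five Lagrange points are all negative, so this range contains every topological type of energy hypersurface. An orbit is called parabolic in the future, or in the past, if $|q|\to\infty$ and its speed $|\dot q+iq|$ in the inertial frame tends to zero in that time direction.

The problem of finding infinitely many periodic orbits of prescribed energy, with no smallness assumption on $\mu$, goes back to Poincar\'e \cite{Poi12}, whose geometric theorem it motivated, and to Birkhoff \cite{Bir15}. For small $\mu$ there are many results, see e.g.\ \cite{Bir15, LS80, BM00}. For arbitrary $\mu$ and very negative energy, such orbits were found by Conley \cite{Con63} near the primaries. In the same regime, Guardia, Mart\'in and Seara \cite{GMS16} proved that McGehee's manifolds of parabolic orbits \cite{McG73} intersect transversally, which yields a horseshoe far from the primaries. A computer-assisted proof for particular values of the parameters was given in \cite{CGMSZ22}. Symplectic methods apply below and slightly above the first critical value of $E$, where the bounded components of the energy levels are of contact type \cite{AFKP12}. Such a component has two or infinitely many periodic orbits by \cite{CGHHL23}, and infinitely many above the critical value; see also \cite{LS25}. Variational methods have given periodic orbits with prescribed period, but with no control on the energy, see e.g.\ \cite{KS22}. As far as we know, the problem has remained open for general $\mu$ outside these ranges of energy. Our main result solves it on almost every negative energy level.

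\begin{thm}\label{t:main}
Let $\mu\in(0,1)$. For almost every $e<0$, the restricted three-body problem has infinitely many periodic orbits with energy $e$. More precisely, there are a constant $C>0$ and a set $\KK\subset\N$ of positive upper density such that, for each $k\in\KK$, there is a periodic orbit $q_k$ with energy $e$ and minimal period $T_k$ satisfying
\[
|T_k-2\pi k|\leq C,\qquad \min|q_k|\leq C,\qquad C^{-1}k^{2/3}\leq\max|q_k|\leq Ck^{2/3}.
\]
\end{thm}

As in \cite{AABMT17}, a null set of energies is lost in the compactness argument, and we do not know whether the conclusion holds for every $e<0$. The theorem makes no claim about $e\geq0$, nor about the bounded components of the energy levels.

The orbits $q_k$ behave like long-period comets: in each period they spend a bounded time near the primaries and make a single long excursion. This allows us to pass to the limit, and to show without any perturbative assumption that the two manifolds of parabolic orbits meet.

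\begin{thm}\label{t:parabolic}
Let $\mu\in(0,1)$. For almost every $e<0$, there is an orbit with energy $e$ that is parabolic both in the past and in the future. It is a locally uniform limit of periodic orbits with energy $e$.
\end{thm}

The closest earlier result of this kind is due to Paradela and Terracini \cite{PT22}. For a different model, the restricted isosceles problem, they combined a mountain pass with the monotonicity argument to find doubly parabolic orbits for almost every angular momentum. They went on to construct oscillatory motions, which we do not attempt.

\begin{rem}
Below the second critical value of $E$, the unbounded component of the Hill region is separated from the primaries. In this range the orbits $q_k$ with $k$ large, and their limit, have no collisions. At higher energies we do not exclude regularized collisions.
\hfill\qed
\end{rem}

The waist is a body at rest at infinity in the inertial frame. In the rotating frame it turns clockwise with period $2\pi$. We will show that the mountain pass leading out of its $k$-th iterate has height $3\pi k^{1/3}+O(1)$, locally uniformly in the energy. Because the error is bounded, Struwe's monotonicity argument \cite{Str90} gives estimates that are uniform in $k$. These estimates distinguish the minimax orbits, and replace the non-mountain pass theorem for high iterates used in \cite{AABMT17}. The use of a sublinear height to tell orbits apart is in the spirit of \cite{Ban80, BH84}.

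In Section~\ref{s:action} we regularize the problem, introduce the free-period action, and study it near infinity. Section~\ref{s:proof} contains the proofs of Theorems~\ref{t:main} and~\ref{t:parabolic}.

\section{The free-period action and the waist at infinity}\label{s:action}

\subsection{The variational principle}\label{ss:principle}

We use the classical regularization of Thiele and Burrau, see \cite[Chapter~3]{Sze67}. Consider the cylinder $X=\C/2\pi i\Z$, with coordinate $z=x+iy$, and the map
\[
\Phi:X\to\C,\qquad \Phi(z)=\tfrac12-\mu+\tfrac12\cosh z.
\]
This is a double cover branched over the primaries. It maps each half-cylinder $\{\pm x>0\}$ conformally onto the complement of the segment $[a_1,a_2]$. The distances $r_j=|\Phi-a_j|$ are the smooth functions $(\cosh x\pm\cos y)/2$. Hence
\[
D:=|\Phi'|^2=r_1r_2,\qquad W:=D\cdot(U\circ\Phi)=m_1r_2+m_2r_1
\]
are smooth on $X$, and $W\geq\min\{m_1,m_2\}>0$. For $e\in\R$, we define a smooth Lagrangian on $X$ by
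\[
L_e(z,z')=\tfrac12\big|z'+i\Phi(z)\overline{\Phi'(z)}\big|^2+W(z)+eD(z).
\]
Given a curve $z(s)$, we set $q=\Phi(z)$ and introduce the physical time $t$ by $\diff t=D\,\diff s$. Dots will always denote derivatives in $t$. Away from the branch points we have $L_e\,\diff s=(L+e)\,\diff t$, and the energy of $L_e$ equals $D\cdot(E-e)$. Thus the solutions of $L_e$ on its zero energy level $N_e\subset \mathrm{T}X$ project to the solutions of $L$ with energy $e$, and continue them through collisions. By an \textbf{orbit with energy $e$} we mean such a projection, parametrized by physical time.

Physical time defines a complete continuous flow on $N_e$. Indeed, $|z'|^2=2W>0$ at the branch points, so $t$ is strictly increasing along each solution. During a bounded interval of physical time a solution stays in a compact subset of $N_e$, because the acceleration in the inertial frame is bounded on $\{|q|\geq2\}$. In such a compact set, a unit interval of the time $s$ takes a physical time that is bounded away from zero.

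For $k\in\N$, let $\M_k$ be the space of pairs $(\gamma,p)$, where $p>0$ and $\gamma\in W^{1,2}_{\mathrm{loc}}(\R;\C)$ satisfies $\gamma(\cdot+1)=\gamma-2\pi ik$. A pair represents the $p$-periodic loop $z(s)=\gamma(s/p)$ in $X$. With the coordinates $(\gamma,\log p)$, the space $\M_k$ is an affine Hilbert space. It carries the smooth functionals
\[
S=\int_0^pL_0(z,z')\,\diff s,\qquad T=\int_0^pD(z)\,\diff s,\qquad \tau=T-2\pi k,
\]
which are invariant under the translation $\gamma\mapsto\gamma+2\pi i$. Here $T$ is the physical period, and we call $\tau$ the \textbf{delay}. Up to a constant, $S+e\tau$ is the free-period action functional of $L_e$. Its critical points therefore give periodic orbits with energy $e$.

Along any curve, we will write
\[
q=r\exp(i\theta),\qquad v=\dot q+iq,\qquad G=r^2(\dot\theta+1).
\]
The velocity and the angular momentum in the inertial frame are $\exp(it)v$ and $G$, and $|v|^2=\dot r^2+G^2/r^2$. By the Cauchy--Schwarz inequality, every loop in $\M_k$ satisfies
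\begin{equation}\label{e:oscillation}
\max r-\min r\leq\int_0^T|v|\,\diff t\leq\sqrt{2TS}.
\end{equation}

\subsection{Orbits far from the primaries}

From now on we fix $\mu$ and two energy values $e_-<e_+<0$. It suffices to prove the theorems for almost every $e\in(e_-,e_+)$. Constants may depend on $\mu$ and $e_\pm$, but never on $k$.

We have $U\geq1/(r+1)$ everywhere, and for $r\geq2$
\[
U\leq\frac1{r-1},\qquad \partial_rU=-r^{-2}+O(r^{-3}),\qquad\partial_\theta U=O(r^{-2}).
\]
Along an orbit with energy $e$, the inertial energy $h=\frac12|v|^2-U$ satisfies
\[
h=G+e,\qquad \dot h=\dot G=\partial_\theta U,\qquad \ddot r=G^2r^{-3}+\partial_rU.
\]

\begin{lem}\label{l:far}
The following holds for all sufficiently large $R$. Consider an arc of an orbit with energy $e\in[e_-,0]$ that is contained in $\{r\geq R\}$, and on which $r$ has an interior local maximum. Then, on the whole arc,
\begin{equation}\label{e:far}
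|G|\leq2-e_-,\qquad \ddot r\leq-\frac1{2r^2},\qquad \dot r^2\leq\frac4r.
\end{equation}
In particular, no periodic orbit with energy in $[e_-,0]$ is contained in $\{r\geq R\}$.
\end{lem}

\begin{proof}
We take $R\geq4(2-e_-)^2$ so large that $-\frac32\leq r^2\partial_rU\leq-\frac34$ for $r\geq R$. At the local maximum we have $\dot r=0$ and $G^2\leq\frac32r$, and so $h<1$.

Suppose that $h$ reaches the value $2$. Then there is a compact time interval on which $h\geq1$, and at whose endpoints $h$ takes the values $1$ and $2$. On this interval
\[
\tfrac{\diff^2}{\diff t^2}r^2=2|v|^2+2r\,\partial_rU\geq2.
\]
Hence $r^2\geq R^2+(t-t_0)^2$, where $t_0$ is a minimum point of $r$ on the interval. Since $\dot h=O(r^{-2})$, the total variation of $h$ there is $O(1/R)$. This is a contradiction if $R$ is large.

Therefore $-1\leq h<2$ on the arc, which gives the bound on $G$. It follows that $-2r^{-2}\leq\ddot r\leq-\frac12r^{-2}$. In particular, $r$ is monotone on each side of the maximum. Integrating the lower bound on $\ddot r$ from the maximum, we obtain $\frac12\dot r^2\leq2/r$.
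\end{proof}

We fix such an $R$, and note that $R\geq2e_-^2+2$. We set $X_0=\Phi^{-1}\{r\leq R\}$, and we denote by $X_\pm$ the component of $\Phi^{-1}\{r\geq R\}$ contained in $\{\pm x>0\}$.

\subsection{The iterates of the waist}

For $\lambda\geq R$, the curve $q(t)=\lambda\exp(-it)$, $t\in[0,2\pi k]$, lifts to a loop in $X_+$ that belongs to $\M_k$. Its delay is zero, and $S\to0$ as $\lambda\to\infty$. We are about to see that $S+e\tau>0$ for all the loops in $X_+$. In this sense, the circle at infinity and its iterates are local minimizers of the action.

To measure the depth of these minima we compare with the Kepler problem. Set
\[
K(T)=3\pi\Big(\frac T{2\pi}\Big)^{1/3},\qquad \kappa_k=K(2\pi k)=3\pi k^{1/3}.
\]
We need the collinear case of a theorem of Gordon \cite{Gor77}.

\begin{thm}[Gordon]\label{t:gordon}
Every non-negative $\rho\in W^{1,2}([0,T])$ with $\rho(0)=\rho(T)=0$ satisfies
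\[
\int_0^T\Big(\tfrac12\dot\rho^2+\frac1\rho\Big)\diff t\geq K(T).
\]
Equality holds for the ejection-collision solution of $\ddot\rho=-\rho^{-2}$ with duration $T$, whose maximum is $2(T/2\pi)^{2/3}$.
\hfill\qed
\end{thm}

For a loop in $\M_k$, we define
\[
\rho=\max\{r,R\}+R+2,\qquad J=\int_0^T\Big(\tfrac12\dot\rho^2+\frac1\rho\Big)\diff t.
\]
Since $\rho$ is constant on $X_0$, it is a $W^{1,2}$ function of physical time even if the loop has collisions. Consider an arc of the loop with both endpoints in $X_0$. We can extend $\rho$ at both ends by a fixed function of finite action that joins $2R+2$ to $0$. Since $K$ is increasing, Theorem~\ref{t:gordon} gives a constant $C_1>0$ such that, if the arc has physical duration $t$,
\begin{equation}\label{e:arc}
\int_{\mathrm{arc}}\Big(\tfrac12\dot\rho^2+\frac1\rho\Big)\geq K(t)-C_1.
\end{equation}

\begin{lem}\label{l:comparison}
There is $\delta>0$ such that the following hold for all $k\in\N$.
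\begin{itemize}
\item[(i)] $S+e\tau\geq J$ for all $e\in[e_-,0]$ and all loops of $\M_k$ contained in $X_+$.
\item[(ii)] $S+\delta\tau\geq J$ on the whole of $\M_k$.
\end{itemize}
\end{lem}

\begin{proof}
For $r\geq R$ we have
\[
\frac1{r+1}-\frac1{r+R}\geq\frac{R-1}{4r^2}\geq\frac{e_-^2}{2r^2}.
\]
Completing the square in $G$, we deduce that, for $r\geq R$ and $|a|\leq|e_-|$,
\begin{equation}\label{e:pointwise}
\tfrac12|v|^2+U+a\frac G{r^2}\geq\tfrac12\dot r^2+\frac1{r+1}-\frac{a^2}{2r^2}\geq\tfrac12\dot\rho^2+\frac1\rho.
\end{equation}
A loop of $\M_k$ contained in $X_+$ has $\int\diff\theta=-2\pi k$, and so $\tau=\int Gr^{-2}\,\diff t$. This proves (i).

The forms $\pm\diff\theta-\diff y$ are exact on $X_\pm$. Hence there is a closed 1-form $\eta$ on $X$ that is cohomologous to $\diff y$ and equals $\pm\diff\theta$ on $X_\pm$. On $\M_k$ we have
\[
S+\delta\tau=\int_0^p\Big(L_0(z,z')+\delta\big(D+\eta(z')\big)\Big)\diff s.
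\]
The expression $(D+\eta(z'))\,\diff s$ equals $Gr^{-2}\,\diff t$ on $X_+$, and $(2-Gr^{-2})\,\diff t$ on $X_-$. If $\delta\leq|e_-|$, inequality~\eqref{e:pointwise} gives the required bound on the integrand over both ends. Over the compact set $X_0$, the kinetic term of $L_0$ absorbs the linear term, and for $\delta$ small
\[
L_0(z,z')+\delta\big(D+\eta(z')\big)\geq\frac W2\geq\frac D{2R+2}=\frac D\rho.
\]
This proves (ii).
\end{proof}

\begin{lem}\label{l:barrier}
For all sufficiently large $k$, every loop of $\M_k$ that meets $X_0$ has the following properties.
\begin{itemize}
\item[(i)] If $\tau\geq0$ and the loop is contained in $X_+$, then $S+e\tau\geq\kappa_k-C_1$ for all $e\in[e_-,0]$.
\item[(ii)] If $\tau\leq0$, then $S\geq\kappa_k-C_1+\frac12\delta|\tau|$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{e:arc} we have $J\geq K(T)-C_1$, so (i) follows from Lemma~\ref{l:comparison}(i). If $\tau\leq0$, the concavity of $K$ gives
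\[
K(T)\geq\kappa_k\frac{T}{2\pi k}=\kappa_k-\tfrac32k^{-2/3}|\tau|.
\]
Thus (ii) follows from Lemma~\ref{l:comparison}(ii) as soon as $3k^{-2/3}\leq\delta$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

\subsection{Minimax procedures}

Lemma~\ref{l:barrier} shows that leaving the $k$-th iterate of the waist costs at least $\kappa_k-C_1$. We now construct a way out whose cost exceeds this by a bounded amount. Following Bangert's idea, we do not move all the $k$ turns at once, but bring only a bounded portion of the loop near the primaries.

\begin{lem}\label{l:path}
There are $C_2>0$ and, for all sufficiently large $k$, a continuous path $\Theta_k:[0,1]\to\M_k$ with the following properties.
\begin{itemize}
\item[(i)] $\Theta_k(0)$ is contained in $X_+\setminus X_0$, and $\Theta_k(1)$ meets $X_0$.
\item[(ii)] Along the path, $\tau\geq0$ and $|q(0)|\leq k^2$.
\item[(iii)] For all $e\in[e_-,e_+]$, the functional $S+e\tau-\kappa_k$ is at most $C_2$ along the path, and at most $-C_1-1$ at its endpoints.
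\end{itemize}
\end{lem}

\begin{proof}
Let $\rho_k$ be the ejection-collision solution of duration $2\pi k$ from Theorem~\ref{t:gordon}. As $\lambda$ decreases from $2k^{2/3}+1$ to $R$, consider the loops
\[
q(t)=\max\{\rho_k(t)+1,\lambda\}\exp(-it),\qquad t\in[0,2\pi k].
\]
They are piecewise smooth and uniformly Lipschitz. Lifted to $X_+$ and parametrized by $s$, they form a continuous path in $\M_k$ along which $\tau=0$. Since $|v|\leq|\dot\rho_k|$ and $U\leq1/\rho_k$, we have $S\leq\kappa_k$ on this path. The initial loop is a circle with $S\leq\pi k^{1/3}=\kappa_k/3$. The final loop is based at the point $z_0\in X_0\cap X_+$ lying over $q=R$.

Next, choose $\lambda_0\geq R$ with $1/(\lambda_0-1)\leq|e_+|/2$. The circle $\lambda_0\exp(-it)$, $t\in[0,2\pi]$, has one lift to $X_+$ and one to $X_-$. For $e\leq e_+$ both lifts satisfy $S+eT\leq\pi e_+<0$, and they wind around the cylinder in opposite directions. We connect the $j$-fold iterate of each lift to $z_0$ by a fixed arc, traversed back and forth, and we concatenate the results. For $j$ large we obtain a \emph{contractible} piecewise smooth loop $\beta:[0,p_0]\to X$, based at $z_0$ and independent of $k$, such that
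\[
S(\beta)+eT(\beta)\leq-C_1-1,\qquad\forall e\in[e_-,e_+].
\]
We lift $\beta$ to a closed curve in $\C$, and shrink it by setting
\[
\beta_u(s)=z_0+u\big(\beta(s/u)-z_0\big),\qquad s\in[0,up_0],\quad u\in(0,1].
\]
We continue the previous path by concatenating its final loop with $\beta_u$, as $u$ goes from $0$ to $1$. The loops $\beta_u$ are uniformly Lipschitz, and the resulting path is continuous in $\M_k$. Since $S$ and $T$ are additive under concatenation, the lemma holds with $C_2=\sup_uS(\beta_u)$.
\end{proof}

We now make two modifications of the action. The first is a penalization of the base point, as in \cite{BG92}, which keeps loops from escaping to infinity. The second is a truncation of the delay, which makes the dependence on $e$ monotone up to an error independent of $k$. Fix $C_3>2(C_1+C_2)/\delta$ and a smooth function $\chi:\R\to[-C_3-1,\infty)$ such that $0\leq\chi'\leq1$, and $\chi(\tau)=\tau$ for $\tau\geq-C_3$. For $e\in[e_-,e_+]$, we define a $C^1$ functional on $\M_k$ by
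\[
A_e=S+e\,\chi(\tau)+f-\kappa_k,\qquad\mbox{where } f=\max\big\{|q(0)|-k^2,0\big\}^2.
\]
We will see that neither modification affects the critical points that we find.

Let $k_0$ be such that Lemmas~\ref{l:barrier} and~\ref{l:path} hold for $k\geq k_0$. For these $k$, we denote by $\PP_k$ the family of continuous paths in $\M_k$ with the same endpoints as $\Theta_k$, and we set
\[
c_k(e)=\inf_{\Theta\in\PP_k}\max A_e\circ\Theta.
\]

\begin{lem}\label{l:minimax}
For all $k\geq k_0$ and $e\in[e_-,e_+]$ we have $-C_1\leq c_k(e)\leq C_2$, and $A_e\leq c_k(e)-1$ at the endpoints of $\Theta_k$. Moreover, the function $e\mapsto c_k(e)+(C_3+1)e$ is non-decreasing.
\end{lem}

\begin{proof}
On any path in $\PP_k$, the first loop that meets $X_0$ is contained in $X_+$. If its delay is non-negative, Lemma~\ref{l:barrier}(i) gives $A_e\geq-C_1$. If its delay is negative, then $e\chi(\tau)\geq0$, and Lemma~\ref{l:barrier}(ii) gives the same bound. Along $\Theta_k$ we have $A_e=S+e\tau-\kappa_k$, so the two upper bounds follow from Lemma~\ref{l:path}. The last assertion holds because $\chi+C_3+1\geq0$.
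\end{proof}

\subsection{Critical points with bounded delay}

In the next two lemmas $k$ and $e$ are fixed. Boundedness and convergence in $\M_k$ are understood modulo translations by $2\pi i\Z$.

\begin{lem}\label{l:PS}
For all $a,b\in\R$, the set $\{A_e\leq a,\ \tau\leq b\}$ is bounded in $\M_k$. Every sequence in this set along which $\diff A_e\to0$ has a convergent subsequence.
\end{lem}

\begin{proof}
On this set $T$, $S$ and $f$ are bounded. By \eqref{e:oscillation}, the loops lie in a fixed compact subset of $X$. The period $p$ is bounded, since $S\geq p\min W$. The form of $L_0$ then shows that $\|\gamma'\|_{L^2}^2/p$ is bounded. As $\|\gamma'\|_{L^2}\geq2\pi k$, the period $p$ is also bounded away from zero. This proves the first assertion.

Let $(\gamma_n,p_n)$ be a sequence as in the statement. After passing to a subsequence, $p_n\to p>0$, and $\gamma_n\to\gamma$ uniformly and weakly in $W^{1,2}$. These convergences give
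\[
o(1)=\diff A_e(\gamma_n,p_n)(\gamma_n-\gamma,0)=\frac1{p_n}\int_0^1\langle\gamma_n',\gamma_n'-\gamma'\rangle+o(1).
\]
Hence $\gamma_n\to\gamma$ strongly.
\end{proof}

We will use the quantitative deformation lemma \cite[Lemma~2.3]{Wil96} in the following form. Let $A$ be a $C^1$ function on a Hilbert space, $Y$ a subset, $c\in\R$, and $\epsilon,\ell>0$. Suppose that $\|\diff A\|\geq8\epsilon/\ell$ at all points of $\{|A-c|\leq2\epsilon\}$ within distance $2\ell$ of $Y$. Then there is a continuous self-map of the space that does not increase $A$, fixes the points of $\{A<c-2\epsilon\}$, and sends $Y\cap\{A\leq c+\epsilon\}$ into $\{A\leq c-\epsilon\}$.

\begin{lem}\label{l:struwe}
Let $k\geq k_0$, and assume that $c_k$ is differentiable at $e\in(e_-,e_+)$. Then $A_e$ has a critical point in $\M_k$ with critical value $c_k(e)$ and delay $\tau\leq|c_k'(e)|+4$.
\end{lem}

\begin{proof}
This is Struwe's argument. We write $c=c_k(e)$ and $b=|c_k'(e)|+3$. Choose a sequence $\epsilon_n\downarrow0$ and paths $\Upsilon_n\in\PP_k$ on which $A_{e+\epsilon_n}\leq c_k(e+\epsilon_n)+\epsilon_n$. Since $A_e=A_{e+\epsilon_n}-\epsilon_n\chi(\tau)$ and $\chi$ is bounded from below, we have $\max A_e\circ\Upsilon_n\to c$. For large $n$, at every point of $\Upsilon_n$ where $A_e\geq c-\epsilon_n$,
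\[
\chi(\tau)\leq\frac{c_k(e+\epsilon_n)-c}{\epsilon_n}+2\leq b.
\]
Hence $\Upsilon_n$ is contained in $\{A_e<c\}\cup Y$, where $Y=\{|A_e-c|\leq1,\ \tau\leq b\}$.

The set $Y$ is bounded by Lemma~\ref{l:PS}, and $\tau$ is Lipschitz on bounded sets. Thus, for some $\ell>0$, we have $\tau\leq b+1$ within distance $2\ell$ of $Y$. Suppose that there is no critical point at level $c$ with $\tau\leq b+1$. By Lemma~\ref{l:PS}, the hypothesis of the deformation lemma then holds for some small $\epsilon\in(0,1/2)$. The resulting map fixes the endpoints of our paths, by Lemma~\ref{l:minimax}. For large $n$ it carries $\Upsilon_n$ to a path of $\PP_k$ contained in $\{A_e<c\}$, which is impossible.
\end{proof}

\begin{lem}\label{l:genuine}
Let $b>0$, and let $k$ be sufficiently large in terms of $b$. Consider a critical point of $A_e$ in $\M_k$, where $e\in[e_-,e_+]$, with critical value in $[-C_1,C_2]$ and delay $\tau\leq b$. Then it is a periodic orbit with energy $e$, it meets $X_0$, and it satisfies
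\begin{equation}\label{e:bounds}
-C_3<\tau\leq b,\qquad S\leq\kappa_k+C_2+|e_-|\,b.
\end{equation}
\end{lem}

\begin{proof}
The bound on $S$ follows from $A_e\leq C_2$. Together with $T\leq2\pi k+b$ and \eqref{e:oscillation}, it gives
\begin{equation}\label{e:length}
\max r-\min r\leq\int_0^T|v|\,\diff t=O(k^{2/3}).
\end{equation}
The critical point equation reads $\diff S+e'\diff T+\diff f=0$, where $e'=e\chi'(\tau)\in[e_-,0]$. The term $f$ depends only on the base point. Hence $q|_{[0,T]}$ is an arc of an orbit with energy $e'$, and it closes up to a periodic orbit if $|q(0)|\leq k^2$.

Suppose instead that $|q(0)|>k^2$. The boundary term of the first variation gives
\begin{equation}\label{e:kink}
2\big(|q(0)|-k^2\big)=|v(T)-v(0)|.
\end{equation}
By \eqref{e:length} we have $r\geq k^2/2$ on the whole loop, and so $\int|G|r^{-2}\,\diff t=o(1)$. The loop lies in one of the ends $X_\pm$, and accordingly
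\[
\mp2\pi k=\int\diff\theta=\int_0^T Gr^{-2}\,\diff t-T.
\]
It therefore lies in $X_+$, and $\tau=o(1)$. By \eqref{e:length}, the average of $|v|$ is $O(k^{-1/3})$. The inertial velocity $\exp(it)v$ varies by at most $T\max|\nabla U|=O(k^{-3})$ along the loop. Hence $|v|$ is bounded, and so is $G=h-e'$. Since $r(0)=r(T)$, there is a time at which $\dot r=0$, and at that time $|v|=|G|/r=O(k^{-2})$. We conclude that $|v|=O(k^{-2})$ on the whole loop. Then $S=O(1/k)$, and $f=o(1)$ by \eqref{e:kink}. The critical value is thus $-\kappa_k+o(1)$, which is less than $-C_1$ for large $k$. This is a contradiction.

So $q$ is a periodic orbit with energy $e'$, and it meets $X_0$ by Lemma~\ref{l:far}. If we had $\tau\leq-C_3$, Lemma~\ref{l:barrier}(ii) would give $A_e\geq\frac12\delta C_3-C_1>C_2$. Therefore $\tau>-C_3$, and so $e'=e$.
\end{proof}

\subsection{The main multiplicity result}

It remains to bound the derivatives $c_k'(e)$ for many values of $k$ at one and the same energy.

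\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:minimax}, the functions $g_k=c_k'+C_3+1$ are defined and non-negative almost everywhere, and
\[
\int_{e_-}^{e_+}g_k(e)\,\diff e\leq C_1+C_2+(C_3+1)(e_+-e_-).
\]
By Fatou's lemma, at almost every $e\in(e_-,e_+)$ all the functions $c_k$ are differentiable and
\[
m:=\liminf_{n\to\infty}\frac1n\sum_{k=k_0}^ng_k(e)<\infty.
\]
We fix such an energy $e$, and from now on we allow constants to depend on it. The set $\KK$ of those $k\geq k_0$ with $g_k(e)\leq2m+2$ has upper density at least $1/2$, and $|c_k'(e)|$ is bounded on $\KK$. We will freely discard finitely many elements of $\KK$.

For each $k\in\KK$, Lemmas~\ref{l:struwe} and~\ref{l:genuine} provide a periodic orbit $q_k$ with energy $e$ that satisfies \eqref{e:bounds}, with $b$ independent of $k$. Its physical period is $T_k=2\pi k+O(1)$, and after a time shift $|q_k(0)|\leq R$. The upper bound on $\max|q_k|$ follows from \eqref{e:length}. The lower bound follows from
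\[
\frac{T_k}{\max|q_k|+1}\leq\int_0^{T_k}U(q_k)\,\diff t\leq S=O(k^{1/3}).
\]
In particular, infinitely many of the orbits $q_k$ are geometrically distinct.

Finally, we show that $q_k$ makes only one long excursion. By Lemma~\ref{l:comparison}(ii) and \eqref{e:bounds}, we have $J\leq K(T_k)+O(1)$. Suppose that $0<t\leq T_k/2$, and that $|q_k(t)|\leq R$ or $|q_k(-t)|\leq R$. We cut the loop at this time and at time $0$, and apply \eqref{e:arc} to both arcs. This gives
\[
K(t)+K(T_k-t)\leq K(T_k)+O(1).
\]
On the other hand, by concavity,
\[
K(T_k)-K(T_k-t)\leq K(2t)-K(t)=(2^{1/3}-1)K(t).
\]
Hence $(2-2^{1/3})K(t)=O(1)$. There is thus $t_*>0$, independent of $k$, such that
\begin{equation}\label{e:excursion}
|q_k(t)|>R,\qquad\forall t\in(t_*,T_k-t_*).
\end{equation}
If $T_k>3t_*$, the interval in \eqref{e:excursion} contains a multiple of $T_k/j$ for every integer $j\geq2$. Since $|q_k(0)|\leq R$, the period $T_k$ is minimal.
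\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:parabolic}]
We keep the energy $e$ and the orbits $q_k$ of the previous proof. Their initial conditions lie in the part of $N_e$ over $X_0$, which is compact. Hence a subsequence converges locally uniformly to an orbit $q$ with energy $e$, and the convergence is smooth away from collisions.

The orbits $q_k$ are uniformly bounded on $[-t_*,t_*]$. For large $k$, the maximum of $|q_k|$ is therefore attained in $(t_*,T_k-t_*)$. By \eqref{e:excursion} and Lemma~\ref{l:far}, the inequalities \eqref{e:far} hold on this interval. In the limit, $q$ satisfies $r\geq R$ and \eqref{e:far} on $(t_*,\infty)$.

On this half-line $r$ is concave and bounded from below, and hence non-decreasing. If $r$ were bounded, the inequality $\ddot r\leq-\frac12r^{-2}$ would force $\dot r\to-\infty$. Thus $r\to\infty$ as $t\to\infty$, and
\[
|v|^2=\dot r^2+\frac{G^2}{r^2}\leq\frac4r+\frac{(2-e_-)^2}{r^2}\longrightarrow0.
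\]
So $q$ is parabolic in the future. The same argument on the intervals $(t_*-T_k,-t_*)$ shows that it is parabolic in the past.
\end{proof}

\end{document}
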